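\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ol}{\overline}
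\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Unbounded Sobolev orbits in the cubic defocusing nonlinear Schr\"odinger equation with an arbitrary convolution potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $s>1$. Guardia showed that the cubic defocusing nonlinear Schr\"odinger equation on the two torus, with a convolution potential $V\in H^{s_0}$, $s_0>0$, has solutions whose $H^s$ norm is multiplied by any prescribed finite factor. Chen recently obtained unbounded orbits for $V=0$, using the integrability of the equation on the circle. We prove that, for every convolution potential with real and bounded Fourier coefficients, there are arbitrarily small data in $H^s$ whose solutions satisfy $\|u(t)\|_{H^s}\to\infty$. No decay, smallness, symmetry or non-resonance of the potential is assumed.
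\end{abstract}

\section{Introduction}
We consider the equation
\begin{equation}\label{eq:NLSV}
-i\partial_tu+\Delta u+V\ast u=|u|^2u,\qquad x\in\TT^2=\RR^2/(2\pi\ZZ)^2 .
\end{equation}
Put $u=\sum a_ne^{in\cdot x}$ and $V\ast e^{in\cdot x}=-v_ne^{in\cdot x}$. Then \eqref{eq:NLSV} reads
\begin{equation}\label{eq:Fourier}
-i\dot a_n=(|n|^2+v_n)a_n+\sum_{n_1-n_2+n_3=n}a_{n_1}\ol{a_{n_2}}a_{n_3}.
\end{equation}
Our only assumption is that the sequence $(v_n)$ is real and bounded. This covers every $V\in L^1(\TT^2)$, and every finite measure, with real Fourier coefficients. Conservation of mass and energy bounds the $H^1$ norm. Growth of the norm $\|u\|_{H^s}=(\sum\langle n\rangle^{2s}|a_n|^2)^{1/2}$ with $s>1$ therefore measures a migration of energy towards high modes.

Bourgain \cite{Bourgain} asked whether this norm can be unbounded along an orbit when $V=0$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found solutions that start arbitrarily small in $H^s$ and become arbitrarily large, and Guardia and Kaloshin \cite{GK} estimated the time that this takes. In the presence of a potential, the known results give finite growth.

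\begin{theorem}[\cite{Guardia,Giuliani}]\label{thm:old}
Let $s>1$, $\KK\gg1$, $\mu\ll1$, and let $V\in H^{s_0}(\TT^2)$ have real Fourier coefficients.
\begin{itemize}
\item[(i)] If $s_0>0$, some nonzero solution satisfies $\|u(T)\|_{H^s}\ge\KK\|u(0)\|_{H^s}$ at a time $T\le\KK^c$.
\item[(ii)] If $s_0>2s$, some solution satisfies $\|u(0)\|_{H^s}\le\mu$ and $\|u(T)\|_{H^s}\ge\KK$ for some $T>0$.
\end{itemize}
\end{theorem}

Part (i) is due to Guardia. The 2012 preprint of \cite{Guardia} states (ii) for all $s_0>0$, but it quotes a bound from \cite{GK} that was later corrected. The published version assumes $s_0>70s/17$, and Giuliani \cite{Giuliani} lowered this to $s_0>2s$.

Bourgain's question itself has just been answered.

\begin{theorem}[\cite{Chen}]\label{thm:Chen}
Let $s>1$ and $V=0$. There are arbitrarily small data in $H^s$ whose solutions satisfy $\|u(t)\|_{H^s}\to\infty$ as $t\to+\infty$.
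\end{theorem}

Chen's proof rests on the complete integrability of the cubic equation on the circle. Birkhoff coordinates control the one dimensional solutions for all time, and the commuting flows are used to compute their Fourier coefficients. Neither tool is available for a general potential. Our main result shows that the conclusion holds nonetheless.

\begin{theorem}\label{thm:main}
Let $(v_n)$ be any bounded real sequence, let $1<s_1<s$, and let $\mu>0$. Then \eqref{eq:NLSV} has a solution $u\in C([0,\infty);H^s(\TT^2))$ such that
\[
\|u(0)\|_{H^s}\le\mu,\qquad \sup_{t\ge0}\|u(t)\|_{H^{s_1}}\le\mu,\qquad \lim_{t\to+\infty}\|u(t)\|_{H^s}=\infty .
\]
\end{theorem}

\begin{remark}
In particular, part (ii) of Theorem \ref{thm:old} holds for every bounded real sequence $(v_n)$. Theorem \ref{thm:main} also holds on $\TT^d$, $d\ge2$, since one can take solutions that depend on two variables only.
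\end{remark}

\begin{remark}
We obtain no rate of growth. Thus Theorem \ref{thm:main} does not contain the time bound of Theorem \ref{thm:old}(i), nor the rates proved in \cite{Chen} for $V=0$. As in \cite{Chen}, the datum depends on $s$ and is not claimed to be smooth.
\end{remark}

Convolution potentials are often introduced to remove resonances. For typical $V$ and large $s$, small solutions stay small for polynomially long times \cite{BG}, and there are many small KAM tori \cite{EK}. On $\RR\times\TT^d$ a generic potential even suppresses the growth of small solutions \cite{GPT}. By Theorem \ref{thm:main}, no bounded potential does so on $\TT^2$.

Let us describe the mechanism. In a datum that is bounded in $H^s$, modes of size $N$ have amplitude $O(N^{-s})$. Four of them interact at rate $O(N^{-2s})$, which explains the threshold $s_0>2s$ when the potential is treated as an error. We cancel the potential instead. Three high modes forming an almost right triangle are coupled by a harmonic of a one dimensional quasi-periodic solution, and the frequency of that harmonic is tuned to the exact mismatch of the triangle.

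The outer architecture is that of \cite{Chen}. There too, right triangles are driven by separate harmonics of a one dimensional solution, each transfer converges to a new one dimensional solution, and the transfers are glued on a half-line. The idea of iterating an instability to get an unbounded orbit goes back to Hani \cite{Hani}. Three ingredients take the place of integrability here.
\begin{itemize}
\item A KAM scheme adds modes to a one dimensional torus while prescribing the frequencies of finitely many harmonics (Section \ref{sec:NF}). Adding modes successively is an idea from \cite{Poschel,BB,BGR}, and we use conservation of momentum as in \cite{GY}.
\item An arithmetic construction makes these prescriptions compatible with the Melnikov conditions, whatever the values $v_n$ are (Section \ref{sec:Lambda}).
\item The required harmonics are bounded from below without explicit formulas (Section \ref{sec:harm}). Laplace's method gives large harmonics of a high power of the solution. Adding suitable high modes then lowers the power, one unit at a time.
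\end{itemize}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Identify $\RR^2$ with $\CC$, write $n\cdot n'$ for the Euclidean product, and consider the square lattice
\[
\LL=\tfrac{1+2i}{5}\,\ZZ[i]=\{(m+im')/5:\ m,m'\in\ZZ,\ m'\equiv2m \bmod 5\}.
\]
It satisfies $\LL\cap\RR=\ZZ$, and $|n|^2\in\frac15\ZZ$ for $n\in\LL$. If $n\in\LL$ and $\re n\notin\ZZ$, then $\ol n\notin\LL$. This lack of symmetry will eliminate some unwanted resonances.

For every integer $m\ge1$, the sequences supported in $5m\LL\subset\ZZ^2$ are invariant under \eqref{eq:Fourier}. The substitution $a_{5mn}(t)=5m\,\tilde a_n(25m^2t)$ divides the potential by $25m^2$ and changes the Sobolev norms by bounded factors. So we may assume that
\[
n\in\LL,\qquad |v_n|\le10^{-3}.
\]
Put $\Omega^0_n=|n|^2+v_n$, and multiply the solution by $e^{-2i\mathcal Mt}$, where $\mathcal M=\sum|a_n|^2$. The equation becomes $\dot a=i\partial_{\ol a}H$, with
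\begin{equation}\label{eq:H}
H=\sum_n\Omega_n^0|a_n|^2-\frac12\sum_n|a_n|^4+\frac12\sum_{\substack{n_1-n_2+n_3=n_4\\ n_1\ne n_2,n_4}}a_{n_1}\ol{a_{n_2}}a_{n_3}\ol{a_{n_4}} .
\end{equation}
We call $\ZZ\subset\LL$ the \emph{axis}. Sequences supported on the axis are invariant, and so are those supported in $\LL_q=\ZZ+q\LL$, where $q$ is a positive integer.

Each transfer of energy follows a finite configuration of right triangles. Given $\bv=x(1+iT)$ and a \emph{ratio} $\la\ne0$, put $\bv'=\la x(1-i/T)$ and $\bv''=\bv+\bv'$. Then $\bv\cdot\bv'=0$, and $\bv''$ is real exactly when $\la=T^2$. Starting from $\ba_0=(1+iT_0)/5$, we form the triangles $(\bv,\bv',\bv'')$
\[
(\ba_{i-1},\bb_i,\ba_i),\qquad(\bb_i,\bb_i',\bc_i)\qquad(1\le i\le J),\qquad(\ba_J,\bb_0',\bc_0).
\]
The first $J$ form the \emph{chain} and have free ratios $\la_1,\dots,\la_J$. The others are the \emph{closing} triangles, and their ratios are chosen so that $\bc_0,\dots,\bc_J$ are real. We call this collection of vectors a \emph{skeleton}. Its parameters are $T_0,\la_1,\dots,\la_J$. We number all the triangles by $j=1,\dots,r$, where $r=2J+1$, and denote their ratios by $\la_j$.

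The \emph{toy model} $\frac{d}{d\tau}\beta=\mathcal X(\beta)$ has one complex unknown for each vector of the skeleton. The triangle $j=(\bv,\bv',\bv'')$ contributes the terms
\[
-g_j\ol{\beta_{\bv'}}\beta_{\bv''},\qquad -g_j\ol{\beta_{\bv}}\beta_{\bv''},\qquad g_j\beta_\bv\beta_{\bv'}
\]
to $\mathcal X_\bv$, $\mathcal X_{\bv'}$, $\mathcal X_{\bv''}$ respectively. Let $\beta^\infty$ be the equilibrium equal to $1$ at $\bc_0,\dots,\bc_J$ and to $0$ elsewhere.

\begin{theorem}\label{thm:toy}
For every $\delta>0$ there are $J$, a compact box $\cQ$ of parameters with nonempty interior, constants $g_j\ge1$, and an orbit $\beta(\tau)=\beta^\infty+O(e^{-\tau})$, $\tau\geq0$, such that
\[
\sum_\bv|\bv|^{2s}|\beta_\bv(0)|^2\le\delta^2|\bc_0|^{2s}\qquad\text{on }\cQ .
\]
On $\cQ$ all vectors have nonzero real part, only the $\bc_i$ are real, and $0<|\la_i|<1$ for $i\le J$.
\end{theorem}

This is proved in Section \ref{sec:toy}. The next theorem realizes such orbits in the full equation. For a compact set $\cT\subset H^s$ and $\eta>0$, let $\cW(\cT,\eta)$ be the set of solutions $u\in C([0,\infty);H^s)$ of \eqref{eq:H} such that for every $t\geq0$ there is $U\in\cT$ with
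\[
\|u(t)-U\|_{H^{s_1}}\le\eta,\qquad\|u(t)-U\|_{H^s}\le\eta e^{\eta t}.
\]

\begin{theorem}\label{thm:approx}
There is a family $\mathfrak T$ of invariant tori, supported on the axis and compact in $H^s$, which has members arbitrarily close to $0$ in $H^s$ and has the following property. Let $\cT\in\mathfrak T$, let $\eta,\KK>0$, and let $q_0$ be prime to $5$. Then there are $\cT'\in\mathfrak T$, $\eta'>0$, $n_*\in\ZZ$, and a multiple $q$ of $q_0$ prime to $5$, such that for every $w\in\cW(\cT',\eta')$ supported in $\LL_q$:
\begin{itemize}
\item[(i)] $|n_*|^s|w_{n_*}(t)|\ge\KK$ for all $t\ge0$;
\item[(ii)] there is $u\in\cW(\cT,\eta)$, supported in $\LL_q$, with $\|u(t)-w(t)\|_{H^{s_1}}\le e^{-\eta't}$ for all $t\ge0$.
\end{itemize}
\end{theorem}

Its proof occupies Sections \ref{sec:NF}--\ref{sec:approx}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\cT_0\in\mathfrak T$ in the $H^s$ ball of radius $\mu/2$, and put $\eta_0=\mu/2$, $q_0=1$. Applying Theorem \ref{thm:approx} successively with $\KK=1,2,\dots$ gives $(\cT_m,\eta_m,q_m,n_m)$ for $m\ge1$.

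Fix $M$ and a solution $u^{M,M}$ on $\cT_M$. Since $\LL_{q_{m+1}}\subset\LL_{q_m}$, part (ii) gives, by downward induction, solutions $u^{M,m}\in\cW(\cT_m,\eta_m)$ with
\[
\|u^{M,0}(t)-u^{M,m}(t)\|_{H^{s_1}}\le\sum_{i=1}^me^{-\eta_it},\qquad 0\le m\le M .
\]
The data $u^{M,0}(0)$ lie in the $H^s$ ball of radius $\mu$. A subsequence therefore converges in $H^{s_1}$ to a point of that ball. As $H^{s_1}$ is an algebra, the solutions converge in $H^{s_1}$, locally uniformly in time, to a solution $u$ with $\|u(t)\|_{H^{s_1}}\le\mu$. It is continuous in $H^s$ by persistence of regularity. By (i) and the last display, $\liminf_{t\to\infty}|n_m|^s|u_{n_m}(t)|\ge m$ for every $m$. Hence $\|u(t)\|_{H^s}\to\infty$.
\end{proof}

\section{The toy model: proof of Theorem \ref{thm:toy}}\label{sec:toy}
A skeleton can be prescribed through the arguments $\phi_i\in(0,\pi/2)$ of the $\ba_i$. One has $\la_i=-\tan\phi_{i-1}\tan(\phi_i-\phi_{i-1})$, $|\bb_0'|=|\bc_0|\sin\phi_J$, and, for $i\geq1$,
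\[
|\ba_{i-1}|=|\ba_i|\cos(\phi_i-\phi_{i-1}),\qquad|\bb_i|,\,|\bb_i'|\le|\bc_i|\le|\bc_0|\frac{|\phi_i-\phi_{i-1}|}{\sin\phi_{i-1}}.
\]
Let $h>0$ be small. Let $\phi_i$ alternate between $\pi/4$ and $\pi/4+h$ for $\lceil h^{-2}\log(1/h)\rceil$ steps. Then take $\phi_i=(1-h)\phi_{i-1}$ for $\lceil h^{-1}\log(1/h)\rceil$ steps. This gives $|\ba_0|\le Ch^{1/2}|\bc_0|$, while $\bb_0'$ and all $\bb_i,\bb_i',\bc_i$ with $i\ge1$ have length at most $Ch|\bc_0|$. Hence
\[
\sum_{\bv\ne\ba_1,\dots,\ba_J,\bc_0}|\bv|^{2s}\le C\big(h^s+h^{2s-2}\log(1/h)\big)|\bc_0|^{2s}.
\]
Since $s>1$, we can fix $h$, and a small box $\cQ$ around this skeleton, so that the left side is at most $\delta^2|\bc_0|^{2s}/8$. It remains to find an orbit bounded by $2$ whose components at $\ba_1,\dots,\ba_J,\bc_0$ are as small as we wish at $\tau=0$.

We use real solutions on which the first integrals take the values
\[
\beta_{\bc_0}^2+\sum_m\beta_{\ba_m}^2=1,\qquad\beta_{\bc_i}^2+\beta_{\bb_i'}^2=1,\qquad\beta_{\bb_i}^2-\beta_{\bb_i'}^2-\sum_{m<i}\beta_{\ba_m}^2=0 .
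\]
These are bounded by $2$. For the triangle $(\ba_J,\bb_0',\bc_0)$ alone, with constant $1$, take $\beta_{\bc_0}=\tanh\tau$ and $\beta_{\ba_J}=\beta_{\bb_0'}=1/\cosh\tau$. We now add the pairs of triangles $(\ba_{i-1},\bb_i,\ba_i)$, $(\bb_i,\bb_i',\bc_i)$ for $i=J,\dots,1$. Both triangles of a pair get the same constant $G$, much larger than the previous ones.

Let $x(\tau)$ be the orbit already constructed, and write $a=\beta_{\ba_{i-1}}$, $\alpha=\beta_{\ba_i}$, $b=\beta_{\bb_i}$. With $\beta_{\bb_i'}=\sin\psi$ and $\beta_{\bc_i}=\cos\psi$ we have
\[
\dot\psi=-Gb,\qquad\dot a=-Gb\alpha,\qquad b^2=a^2+\sin^2\psi .
\]
The old equations are unchanged, except for an extra term $Gab$ in $\dot\alpha$. Solve backwards from a large time $T$, at which the old variables equal $x(T)$, $a=0$, $\psi=\psi_T$ and $b=\sin\psi_T$. By continuity we can choose $\psi_T\in(0,\pi/2]$ so that $\max_{[0,T]}\psi=\pi/2$. Then $b>0$, $\psi(0)=\pi/2$ and $\dot\psi\le-G\sin\psi$, so $\psi\le2e^{-G\tau}$. Also $|a|\le\psi$, because $da/d\psi=\alpha$.

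The extra term is thus $O(Ge^{-2G\tau})$. By Gronwall's lemma the old variables differ from $x$ by $O(e^{-2G\tau})$, uniformly in $T$ and in large $G$. The extra term cancels in the derivative of $(\alpha+ia)e^{-i\psi}$. Integrating once more, we find that this quantity differs from $x_{\ba_i}$ by $O(1/G)$, and that the other old variables differ from $x$ by $O(1/G)$. At $\tau=0$ this says that $a=x_{\ba_i}(0)+O(1/G)$ and $\alpha=O(1/G)$. Letting $T\to\infty$ along a subsequence completes the inductive step and the proof.

\section{The normal form on the axis}\label{sec:NF}
To a large number $\ell$, called the \emph{level}, we attach the scales
\[
K=\ell^7,\qquad B=e^{\ell},\qquad L=e^{\ell^2},\qquad P=e^{\ell^3}.
\]
The scales of the level $\ell'=\ell^4$ are written $K',B',L',P'$. The notations $X\lesssim Y$ and $X=\OO(Y)$ mean $|X|\le B^CY$, whereas $O(\cdot)$ has its usual meaning. A quantity is \emph{negligible} if it is $\OO(e^{-\ell^5})$. In this section, the constants and the lower bound on $\ell$ depend only on $s$, on the number $\epsilon_0$ below, and on the constants in the hypotheses. They do not depend on the number of modes, so the results can be iterated any number of times.

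\subsection{Averaging}
Let $S\subset\ZZ$ be a finite set of \emph{sites}. For $k\in\ZZ^S$ put $|k|=\sum|k_j|$, $\pi(k)=\sum k_jj$ and $\sE(k)=\sum k_jj^2$. The \emph{charge} of $k$ is $\sum k_j$, and $\be_j$ denotes a unit vector.

We use angles $\theta\in\TT^S$, actions $y\in\RR^S$ with the supremum norm, and variables $z_n^+=z_n$, $z_n^-=\ol{z_n}$ for $n\notin S$. The monomial $e^{ik\cdot\theta}y^\alpha z_{n_1}^\pm\cdots z_{n_m}^\pm$ has degree $m$, momentum $\pi(k)+\sum\pm n_i$, and charge $\sum k_j+\sum\pm1$. Given frequencies $\omega,\Omega$, its \emph{divisor} is $|k\cdot\omega+\sum\pm\Omega_{n_i}|$. It is \emph{trivial} if it is a function of $y$ and the $|z_n|^2$. Hamiltonians are real series of monomials of zero momentum and charge, and we speak of divisors only for such monomials.

Write a series as $F=\sum e^{ik\cdot\theta}y^\alpha F_{k\alpha m}(z,\ol z)$, with $F_{k\alpha m}$ homogeneous of degree $m$. Let $|F_{k\alpha m}|$ be the supremum of the moduli of the entries of its symmetric coefficient tensor. For a width $\sigma\leq1$ and a radius $\rho\le1$ define
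\[
\|F\|=\sum e^{\sigma|k|}\rho^{|\alpha|+m}|F_{k\alpha m}|,\qquad[F]=\rho^{-1}\big\|F|_{z=0}\big\|+\rho^{-2}\big\|F-F|_{z=0}\big\| .
\]
The first norm is submultiplicative. To shrink the domain by $\delta$ means to pass to $(\sigma-\delta,e^{-\delta}\rho)$. If $F$ or $G$ has zero momentum, the index contracted in the Poisson bracket is determined by the remaining ones. Cauchy's estimates then give
\begin{equation}\label{eq:bracket}
\|\{F,G\}\|\le C(\delta\delta')^{-1}[F]\,\|G\|,
\end{equation}
where the norms on the right are taken on domains larger by $\delta$ and $\delta'$, and $C$ is absolute. For the same reason, Hamiltonian vector fields are dominated by convolutions and are analytic on $\ell^1$.

All our changes of variables $a=\Phi(\theta,y,z)$ are compositions of polar coordinates and time one maps of Hamiltonians. They are symplectic and injective, and they turn $\mathcal M$ into $\sum y_j+\sum|z_n|^2$ plus a constant. The component $\Phi_n$ has momentum $n$ and charge $1$, so $\Phi$ is encoded by the single series $f=\sum_n\Phi_n$. Substituting $\Phi$ into a form of degree $m$ with entries bounded by $1$ gives a series of norm at most $(2\|f\|)^m$.

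\begin{lemma}\label{lem:aver}
Let $\cD=\omega\cdot y+\sum\Omega_n|z_n|^2$ have constant frequencies and let $F$ be a Hamiltonian. Let $\Pi$ be the projection on a set of monomials, closed under conjugation, whose divisors are at least $\gamma$. Let $\mathsf n\ge1$ be an integer, $0<\delta<\sigma$, and $A=C(\mathsf n/\delta)^2/\gamma$. If $A([F]+\rho^{-2}\|\Pi F\|)$ is less than an absolute constant, there is a symplectic map $\Psi$ with $(\cD+F)\circ\Psi=\cD+F^+$ such that, on the domain shrunk by $\delta$,
\[
\|\Pi F^+\|\le e^{-\mathsf n}\|\Pi F\|,\qquad\|F^+-F+\Pi F\|\le A[F]\|\Pi F\|,\qquad\|g\circ\Psi-g\|\le A[g]\|\Pi F\|
\]
for every series $g$.
\end{lemma}

\begin{proof}
Solve $\{\cD,\chi\}=-\Pi F$. Then $\|\chi\|\le\|\Pi F\|/\gamma$, and $[\chi]\le\rho^{-2}\|\chi\|\ll(\delta/\mathsf n)^2$. By \eqref{eq:bracket}, the Lie series of $\chi$ converges on the domain shrunk by $\delta/\mathsf n$, and changes any $g$ by at most $C(\mathsf n/\delta)^2[g]\|\chi\|$. The new perturbation is $F-\Pi F$ plus a series of norm at most $C(\mathsf n/\delta)^2[F]\|\chi\|\le\|\Pi F\|/3$. Repeat this $\mathsf n$ times. The corrections decrease geometrically, and since $[\,\cdot\,]\le\rho^{-2}\|\cdot\|$, the quantities $[F]$ and $[g]$ at most double.
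\end{proof}

We always take $\delta=1/(100\ell)$ and $\mathsf n=K$ or $K'$, and we put in $\Pi$ only monomials with $|k|\le\mathsf n$. Those with $|k|>\mathsf n$ gain a factor $e^{-\mathsf n\delta}$ when the domain is shrunk by $\delta$. Widths will stay between $1/(2\ell)$ and $1/\ell$. We ignore additive constants in Hamiltonians.

\subsection{Charts}
Fix a small $\epsilon_0>0$. Let $H_L$ be the restriction of $H$ to the modes $n\in\ZZ$ with $|n|\le L$.

\begin{definition}
A \emph{chart of level $\ell$} consists of a set of sites $0\in S\subset[-B,B]$ with $|S|\le\sqrt\ell$, and a change of variables $\Phi$ on the domain $(\sigma,\rho)=(1/\ell,1/B)$, such that
\[
H_L\circ\Phi=h(y)+\sum\Omega_n(y)|z_n|^2+H^{\ge3}+R,
\]
where $H^{\ge3}$ has degree at least $3$. With $\omega=\nabla h$, we require the following for all real $|y|\le1/B$.
\begin{itemize}
\item[(C1)] $h$, $\sum(\Omega_n-n^2)|z_n|^2$ and $H^{\ge3}$ have norm at most $B^2$. Moreover $\|R\|\le1/L$ and $\|f-\epsilon_0e^{i\theta_0}\|\le\epsilon_0/2-1/\ell$.
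\item[(C2)] $|\Omega_n-n^2|$, $\sum_j|\partial_j\Omega_n|$ and $\sum_j|\partial_j\omega_i+\delta_{ij}|$ are at most $10^{-2}-1/\ell$.
\item[(C3)] The nontrivial monomials of degree at most $2$ with $|k|\le K$ have divisors at least $1/B$.
\item[(C4)] For $F=f(\cdot,y,0)$ there is $\theta_*$ with $|F(\theta)|\le|F(\theta_*)|-B^{-1}\dist\big(\theta,\theta_*+\RR(1,\dots,1)\big)^2$.
\end{itemize}
The \emph{central torus} of the chart is $\Phi(\TT^S,0,0)$. For $|n|>L$ we put $\Omega_n=\Omega_n^0$.
\end{definition}

There are charts with $S=\{0\}$ at all large levels. Indeed, put $a_0=\sqrt Ie^{i\theta}$ with $I=\epsilon_0^2+y$. Up to terms of degree at least $3$,
\[
H_L=v_0I-\tfrac12I^2+\sum\Omega_n^0|a_n|^2+\tfrac12I\sum(e^{-2i\theta}a_na_{-n}+\text{c.c.}).
\]
The last sum is removed by the usual Bogoliubov transformation, generated by $i\sum\chi_n(I)(e^{-2i\theta}a_na_{-n}-\text{c.c.})$ with $\chi_n=O(I/n^2)$. This gives $\Omega_n=\Omega_n^0+(A_n^2-I^2)^{1/2}-A_n$, where $A_n=\frac12(\Omega_n^0+\Omega_{-n}^0)-v_0+I$. Conditions (C1)--(C4) follow at once.

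Fix now a chart. A set $S'\subset\{n\in\ZZ:P^{1/2}\le|n|\le P^3\}$ with $|S'|\le\sqrt\ell$ is \emph{admissible} if the following hold for $l\in\ZZ^{S'}$. Here $z^l$ is the product of the $z_M^{l_M}$, with negative powers standing for conjugates.
\begin{itemize}
\item[(A1)] If $0<|l|\le6$, then $|\pi(l)|+|\sE(l)|\ge L^3$.
\item[(A2)] The monomials $e^{ik\cdot\theta}z^lz_n^\pm$ with $|l|=3$, $|k|\le K$, $n\notin S\cup S'$ have divisors at least $1/B$ for all real $|y|\le1/B$.
\end{itemize}
The divisor in (A2) is $|\sE(l)\pm(\pi(l)+\pi(k))^2|+\OO(1)$, and $\pi(k)=\OO(1)$. So $S'$ is admissible if it is \emph{generic}, by which we mean that
\[
|\pi(l)|\ge L^3\quad(0<|l|\le6),\qquad|\sE(l)\pm\pi(l)^2|\ge L\max_{M\in S'}|M|\quad(|l|=3).
\]
A monomial has \emph{type} $(i,j)$ if it has degree $i$ in the variables indexed by $S'$ and degree $j$ in the others.

\begin{proposition}\label{prop:A}
Let $S'$ be admissible and let $y_*$ be real with $|y_*|\le B^{-s-10}$. There is a change of variables $\Phi^1$, on a domain of radius $B^{-C}$ centered at $y=y_*$, such that up to negligible terms
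\[
H_{L'}\circ\Phi^1=h^1(y)+\sum\Omega_n^1(y)|z_n|^2-\frac12\sum_{M\in S'}|z_M|^4+G+E .
\]
Here $h^1-h$, $\Omega^1_n-\Omega_n$ and $E$ are $\OO(1/L)$, and $E$ has degree at least $3$. The series $G=\OO(1)$ contains only types with $j\ge3$ or $i+j\ge6$. Neither $G$ nor $E$ has nontrivial monomials of the types
\begin{equation}\label{eq:types}
(i,0)\ \text{ with }i\le6,\qquad(i,1)\ \text{ with }i\le3,\qquad(1,2).
\end{equation}
Finally, $f^1=f+\sum_{|n|>L}z_n+\OO(1/L)$, plus terms of degree at least $3$ and of norm $\OO(1)$.
\end{proposition}

\begin{proof}
\emph{Decoupling of the high modes.} Consider, in the original variables, the nontrivial quartic monomials of $H_{L'}-H_L$. Up to an error $4\cdot10^{-3}$, their divisors are $2|n_1-n_2||n_1-n_4|\ge2$. First remove those for which this number is at least $L/4$, with a generating function of norm $O(1/L)$. In each of the others, the four indices lie in an interval of length $L/4$. Next remove those whose four indices exceed $2L$ in modulus. The second generating function commutes with $H_L$. On a ball of absolute radius we obtain a map $\Gamma$ with
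\begin{equation}\label{eq:decouple}
H_{L'}\circ\Gamma=H_L+\sum_{L<|n|\le L'}\Big(\Omega_n^0|a_n|^2-\frac12|a_n|^4\Big)+G_0+O(1/L).
\end{equation}
The series $G_0$ involves only modes $|n|>L/2$. It consists of quartic terms in the modes $|n|\le3L$, and of terms of degree at least $6$. In its terms of degree $6$ the indices lie in an interval of length $L/2$, so by (A1) those of type $(6,0)$ are trivial. The map $\Gamma$ is the identity up to $O(1/L)$ and terms of degree at least $3$ in the modes $|n|>2L$. All this is uniform in $L'\le\infty$.

Substitute $\Phi$ for the modes $|n|\le L$. For $|n|>L/2$, the series $\Phi_n|_{z=0}$ has only harmonics with $|k|>K$, so it is negligible. We have reached the stated form, apart from unwanted terms of size $\OO(1/L)$. These are the nontrivial monomials of degree at most $2$ or of the types \eqref{eq:types}.

\emph{Divisors.} We claim that, for $|k|\le K$, the unwanted monomials have divisors at least $1/B$. In degree at most $2$ this is (C3), unless some index exceeds $L$. In that case the divisor is either at least $L$ or equal to $|k\cdot\omega|$, and (C3) applies again. The types $(i,0)$ are covered by (A1) and (C3). The type $(3,1)$ is covered by (A2), or reduces to degree $2$.

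There remain the cubic monomials containing a site of $S'$. If their three signs agree, the divisor is large. For $e^{-ik\cdot\theta}z_nz_{n'}\ol{z_{n''}}$, put $p=\pi(k)=n+n'-n''$ and use
\begin{equation}\label{eq:triad}
|n|^2+|n'|^2-|n''|^2=p^2-2(n-p)\cdot(n'-p).
\end{equation}
One of $|n-p|$, $|n'-p|$ is at least $P^{1/2}/3$, so the divisor is large unless the other vanishes. In that case it equals the divisor of $e^{-ik\cdot\theta}z_p$. The claim follows.

Let $\cD$ have the frequencies at $y_*$, and let $F$ be the rest of the Hamiltonian. On a radius $\rho=B^{-C_1}$ we have $[F]\le B^{C}\rho$, with $C$ independent of $C_1$, and $\|\Pi F\|\lesssim1/L$. For large $C_1$, Lemma \ref{lem:aver} applies with $\gamma=1/B$ and $\mathsf n=K$.
\end{proof}

\subsection{Adding sites with prescribed frequencies}
When some frequencies are prescribed, their integer combinations cannot be moved away from resonance. The following condition keeps these combinations non-resonant.

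\begin{definition}\label{def:sep}
Integers $p_j$ and reals $\Theta_j$, $1\le j\le r$, are \emph{separated at level $\ell$ with charge $c\geq1$} if the following holds. Let $\nu\in\ZZ^r$ with $0<|\nu|\le2K$, let $p=\sum\nu_jp_j$, and let $E$ be an integer with $|E-\sum\nu_j\Theta_j|\le1$. Then
\begin{itemize}
\item[(S0)] if $c\sum\nu_j=0$, then $p\ne0$ and $p\nmid E$;
\item[(S1)] if $c\sum\nu_j=1$, then $E\ne p^2$;
\item[(S2)] if $c\sum\nu_j=2$, then $2E-p^2$ is not a square.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:B}
In the setting of Proposition \ref{prop:A}, let $P^{-C}\le\eps\le1/P$, and let $\eps^2\lesssim\xi_M\le\eps^2$ for $M\in S'$. For each $k\in\ZZ^{S\cup S'}$ with $|k|\leq K'$, let $\EE_k\subset\RR$ have at most $B$ points in every unit interval. Consider either of the following cases.
\begin{itemize}
\item \emph{Free case.} A real point $y_0=y_*+\OO(1/L)$ is given. Only $k=0$ is called tuned.
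\item \emph{Tuned case.} We are given $k_j\in\ZZ^S$ with $|k_j|\lesssim1$, $1\le j\le r$, such that $\varpi\mapsto(k_j\cdot\varpi)_j$ has a right inverse of norm $\OO(1)$. We are also given nonzero $l_j\in\{0,\pm1\}^{S'}$ with disjoint supports. The vectors $k_j'=k_j+l_j$ have a common charge $c\ge1$, and the numbers $\pi(k_j')$ and $\Theta_j'=k_j\cdot\omega(y_*)+l_j\cdot\Omega^0$ are separated at level $\ell'$ with charge $c$. The integer combinations of the $k_j'$ are called tuned.
\end{itemize}
Then there is a chart of level $\ell'$ with sites $S\cup S'$, and in the tuned case a point $y_0=y_*+\OO(1/L)$, with the following properties.
\begin{itemize}
\item[(a)] In the tuned case, $k_j'\cdot\omega'(0)=\Theta_j'$.
\item[(b)] If $|k|\le K'$ and $k$ is not tuned, then $\dist(k\cdot\omega'(y),\EE_k)\ge1/B'$ for all real $|y|\le1/B'$.
\item[(c)] In the coordinates $\Phi^1$, the new central torus satisfies $|y-y_0|\le\eps^2$ and $|z_M|^2=\xi_M(1+O(1/B))$ for $M\in S'$. Its other components $z_n$ form a series of norm at most $\eps^2$.
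\item[(d)] Let $\phi$ be the new angles, $F'=f'|_{y=z=0}$ and $F^1=f^1(\cdot,y_0,0)$. There are $I_M=\xi_M(1+O(1/B))$ such that, in the norm of width $1/(2\ell)$,
\begin{equation}\label{eq:Fprime}
F'(\theta,\phi)=F^1(\theta)+\sum_{M\in S'}\sqrt{I_M}\,e^{i\phi_M}+\OO(\eps/L).
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Put $z_M=\sqrt{I_M}e^{i\phi_M}$ for $M\in S'$. We work on the radius $\rho_0=B^{-1}\min(\eps^2,\min_M\xi_M)$ around $(y_0,\xi)$. The part of type $(i,j)$ of $G+E$ then has norm $\OO(\eps^{i+2j})$, and the types $(4,1)$ and $(2,2)$ occur only in $E$. The Hamiltonian becomes
\[
h^\sharp(y,I)+\sum_{n\notin S'}\Omega_n^1(y)|z_n|^2+H^{\ge3}+\OO(\eps^6/L),
\]
where $h^\sharp$ collects the trivial terms of types $(i,0)$, $i\le6$, and $H^{\ge3}=\OO(\rho^3)$ on every radius $\rho\le\rho_0$. Up to errors $\OO(1/L)$, the map $\omega^\sharp=\nabla h^\sharp$ equals $(\omega(y),(\Omega_M^0)_{M})$, and its derivative is block diagonal with blocks $\nabla\omega$ and $-\mathrm{Id}$. In the tuned case, the right inverse and Brouwer's theorem give $y_0=y_*+\OO(1/L)$ with $k_j'\cdot\omega^\sharp(y_0,\xi)=\Theta_j'$ for all $j$.

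\emph{Choice of the frequencies.} Use $\omega^\sharp$ as a parameter. In the tuned case, restrict it to the affine space $k_j'\cdot\omega^\sharp=\Theta_j'$, and eliminate one coordinate in the support of each $l_j$. Let the remaining coordinates range over a cube of side $\rho_0B^{-C}$ around their values at $(y_0,\xi)$. The eliminated coordinates are affine functions of them with integer coefficients $\OO(1)$. Since $\partial\Omega_n^1/\partial\omega_M^\sharp=\OO(1/L)$ for $M\in S'$, each partial derivative of $\Omega^1_n$ on the cube is at most $1/50$.

If $k$ is not tuned, some partial derivative of $k\cdot\omega^\sharp$ on the cube is a nonzero integer. Hence any one divisor of degree at most $2$ with this $k$, or any one distance to a point of $\EE_k$, is smaller than $\gamma$ on a proportion $\OO(\gamma/\rho_0)$ of the cube. By conservation of momentum and (C2), only $O(B)$ of these functions can be smaller than $1$ for a given $k$. There are at most $(3K')^{2\sqrt\ell}\le B$ vectors with $|k|\le K'$. So at some point of the cube all these functions are at least $\gamma=\eps^2B^{-C}$.

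If $k=\sum\nu_jk_j'\ne0$ is tuned, then $|\nu|\le|k|$ and $k\cdot\omega^\sharp=\sum\nu_j\Theta_j'$. By conjugation we may suppose that its charge is $0$, $1$ or $2$. Put $p=\pi(k)$. Up to an error $1/50$, a divisor of degree at most $2$ is the distance from $k\cdot\omega^\sharp$ to an integer of the form $(n+p)^2-n^2$, $p^2$ or $n^2+(p-n)^2$ respectively. By separation it exceeds $1/2$.

\emph{Averaging.} Center the actions at the chosen point and take the radius $\rho=\gamma B^{-C_1}$. With $\cD$ given by the frequencies at that point, we have $[F]\le B^C\rho$ with $C$ independent of $C_1$. Let $\Pi$ select the nontrivial monomials of degree at most $2$, so that $\|\Pi F\|\lesssim\eps^6/L$. For large $C_1$, Lemma \ref{lem:aver} applies with $\mathsf n=K'$, and leaves a remainder smaller than $1/L'$.

The frequencies $\omega^\sharp$ change by $\OO(\eps^4/L)$, and the quantities in (C2) by $\OO(1/L)$. Move the center by $\OO(\eps^4/L)$ to restore the chosen value of $\omega^\sharp$, and restrict to the domain $(1/\ell',1/B')$. This gives (C1)--(C3), (a) and (b). The last estimate of Lemma \ref{lem:aver}, applied to the actions, to $\sum z_n$ and to $f^1$, shows that each changes by $\OO(\eps^2/L)$. This gives (c) and (d), and (d) holds equally at any real $|y|\le1/B'$.

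It remains to check (C4). Put $\psi_M=\phi_M-\arg F^1(\theta)$. By \eqref{eq:Fprime},
\[
|F'|=|F^1(\theta)|+\sum\sqrt{I_M}\cos\psi_M+\OO(\eps/L)\qquad\text{in }C^2 .
\]
Work modulo the common phase. By (C4) for the old chart, there is a product of balls on which the Hessian of the main term is at most $-\eps B^{-C}$. Outside the product of the balls of half the radius, the main term is smaller than its maximum by at least $\eps B^{-C}$. Both facts survive the error, and they imply (C4) at level $\ell'$.
\end{proof}

By \eqref{eq:Fprime} and conservation of momentum, every point of the new central torus is at $H^s$ distance at most
\begin{equation}\label{eq:move}
B^{-1}+\OO\Big(\eps\max_{M\in S'}|M|^s\Big)
\end{equation}
from the old one. This is at most $2/B$ if $\eps\le P^{-3s-3}$.

Starting from any chart, apply the free case indefinitely with $S'=\emptyset$ and $y_0=y_*=0$. In such a step the last averaging has a negligible effect. So, apart from a translation of $y$ by at most $P^{-2}$, the functions $\omega(y)$ and $f(\theta,y,0)$ change by $\OO(1/L)$, together with any fixed number of derivatives. The central tori converge in $H^s$ to an invariant torus of $H$. \emph{We let $\mathfrak T$ be the family of all tori obtained in this way}, for all small $\epsilon_0$. Along the defining sequence, $f(\theta,y,0)$ is bounded in $C^4$. The limit of $|f(\cdot,0,0)|$ has a unique and nondegenerate maximum modulo the common phase.

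\section{Construction of the set $\La$}\label{sec:Lambda}
Fix the data of Theorem \ref{thm:toy} and an integer $q_0$ prime to $5$. Constants may now depend on them. We choose in advance all the sites that will be added during one transfer. This is what allows the values $v_n$ to be arbitrary. Put $\ell_m=\ell_0^{4^m}$, with scales $K_m,B_m,L_m,P_m$.

\begin{theorem}\label{thm:Lambda}
Let $\ell_0$ be large and $d\ge2$. Let $p_j^0$ be distinct integers and $\widetilde\Theta_j$ real numbers, $1\le j\le r$, all bounded by $B_0^C$. Then there are
\begin{itemize}
\item real numbers $\Theta_j^0$ with $|\Theta_j^0-\widetilde\Theta_j|\le2$;
\item for $0\le m\le d-2$, sets $S_m=\{M_j^m\}_j\subset[P_m,2P_m]$, with vectors $l_j^m=-\be_{M_j^m}$;
\item a set $S_{d-1}=\{M_j,M_j+1\}_j$ with $|M_j|\asymp P_{d-1}^2$, with vectors $l_j^{d-1}=\be_{M_j+1}-\be_{M_j}$;
\item a skeleton in $\cQ$ and a set $\La=\{N\bv+\alpha_\bv\}_\bv\subset\LL_q$, where $\alpha_\bv\in\ZZ$, $|\alpha_\bv|\le B_d$, and $N=qD\in[P_d,2P_d]$ is prime to $5$, with $q_0\mid q$ and $D\le K_d^C$,
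\end{itemize}
with the following properties. We write $S_d=\La\cap\ZZ$, $p_j^{m+1}=p_j^m+\pi(l_j^m)$, $\Theta_j^{m+1}=\Theta_j^m+l_j^m\cdot\Omega^0$, $p_j=p_j^d$ and $\Theta_j=\Theta_j^d$.
\begin{description}
\item[$1_\La$ {\it Genericity.}] $S_m$ is generic at level $\ell_m$ for $m\ne d-1$. With the scales of level $\ell_{d-1}$, one has $|\sum\nu_jM_j|\ge P^2/B$ for $0<|\nu|\le2K_d$, and $|\sum\nu_jM_j^2\pm(\sum\nu_jM_j)^2|\ge P^4/B$ for $|\nu|=3$.
\item[$2_\La$ {\it Separation.}] For $1\le m\le d$, the numbers $p_j^m,\Theta_j^m$ are separated at level $\ell_m$ with charge $\max(d-m,1)$.
\item[$3_\La$ {\it Resonance.}] The $j$-th triangle $(n,n',n'')$ of $\La$ satisfies $n+n'-n''=p_j$ and $\Omega_n^0+\Omega_{n'}^0-\Omega_{n''}^0=\Theta_j$.
\item[$4_\La$ {\it Position.}] If $n\in\La\setminus\ZZ$, then $\re n\notin\ZZ$.
\item[$5_\La$ {\it Faithfulness.}] Let $n+n'-n''=p\in\ZZ$, with $|p|\le L_d$ and $|(n-p)\cdot(n'-p)|\le L_d$. If two of the three entries lie in $\La$, then $n''\in\{n,n'\}$, or $(n,n',n'')$ is a triangle of $\La$ up to the order of $n,n'$.
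\item[$6_\La$ {\it No other splitting of the axial modes.}] Let $n''\in S_d$ and $n,n'\in\LL_q\setminus\ZZ$. If $n+n'-n''=p_j$ and $\big||n|^2+|n'|^2-|n''|^2-\Theta_j\big|\le1/10$, then $n,n'\in\La$.
\end{description}
\end{theorem}

We use Jarn\'ik's theorem \cite{Jarnik}: a strictly convex arc of length $R\ge1$ contains $O(R^{2/3})$ integer points. It follows that a curve $m^2=aX^2+bX+c$ with $b^2\ne4ac$, or with $a<0$, has $O(R^{2/3})$ integer points in a square of side $R$.

\begin{proof}
\emph{The offsets.} We define linear forms in variables $X,p_1,\dots,p_r$. Put $\alpha_{\ba_0}=X$, and for the triangle $j=(\bv,\bv',\bv'')$ put
\[
x_j=\alpha_\bv-p_j,\qquad\alpha_{\bv'}=p_j-\la_jx_j,\qquad\alpha_{\bv''}=p_j+(1-\la_j)x_j,\qquad E_j=p_j^2+2\la_jx_j^2 .
\]
Recall that $\bv\cdot\bv'=0$ and $\re\bv'=\la_j\re\bv$. So, for every $N$, the corresponding points $n,n',n''$ satisfy
\begin{equation}\label{eq:exact}
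n+n'-n''=p_j,\qquad(n-p_j)\cdot(n'-p_j)=-\la_jx_j^2,\qquad|n|^2+|n'|^2-|n''|^2=E_j .
\end{equation}
Let $2\kappa_j$ be the coefficient of $X^2$ in $E_j$. It does not vanish on $\cQ$.

\emph{The skeleton.} We impose three conditions, for all $0<|\nu|\le2K_d$.
\begin{itemize}
\item[(a)] Two vectors are orthogonal only if they are the legs of one of the $r$ triangles. For vectors with different labels, $\bv\cdot\bw=|\bw|^2$ only if $\bv$ is the hypotenuse and $\bw$ a leg of one of them.
\item[(b)] $\sum\nu_j\kappa_j\ne0$, and $\sum\nu_j\kappa_j^2\pm(\sum\nu_j\kappa_j)^2\ne0$ if $|\nu|=3$. The same holds with the list $(\bc_i)$ in place of $(\kappa_j)$.
\item[(c)] If $\sum\nu_j=2$ and $\nu$ has at least two nonzero entries, the quadratic form $Q_\nu=2\sum\nu_jE_j-(\sum\nu_jp_j)^2$ has rank at least $2$.
\end{itemize}
Let us check that none of them fails identically in the parameters.

The first half of (a) is clear, since the arguments of the $\ba_i$ are independent. For the second half write $\ba_i=(1+it_i)\ba_{i-1}$, with $t$ near $0$. For $i\ge1$, call $\bb_i,\bb_i',\bc_i$ short of index $i$. Each is $t_i$ times a nonzero vector. Call the other vectors long, and suppose that $\bv\cdot\bw\equiv|\bw|^2$.
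\begin{itemize}
\item If both are short, their indices must agree, and the claim follows.
\item If $\bw$ is short and $\bv$ is long, they become orthogonal as $t\to0$. One possibility is $(\bv,\bw)=(\ba_j,\bb_i)$, and then the first order in $t$ forces $j=i$. The other is $(\bb_0',\bb_i')$, and then it gives $T_0^2(t_i+\dots+t_J)\equiv-t_i$, which is false.
\item If $\bw$ is long, setting $t=0$ leaves $(\bc_0,\bb_0')$, $(\bc_0,\ba_j)$ and $(\ba_i,\ba_j)$. In the second case the derivative in $t_J$ forces $j=J$. In the third, $\re(\ba_i/\ba_j)\equiv1$ forces $i=j+1$.
\end{itemize}

For (b), let the ratios of the chain tend to $0$. The $\kappa_j$ are then comparable to $1$, $\la_i$, $\la_i^2$, and the $\bc_i$ to $1$, $\la_i$, where $i\le J$. With $\la_i=h^{3^i}$ and $h\to0$, the members of each list have distinct orders of magnitude. In the linear expression the largest term dominates. In the quadratic one the largest square dominates or, if its coefficient vanishes, the product of the two largest members does.

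For (c), set the ratios of the chain equal to $0$, and let $i'$ be the number of the triangle $(\bb_i,\bb_i',\bc_i)$. Then $\sum\nu_jE_j$ is the direct sum of the blocks
\[
\nu_ip_i^2+\nu_{i'}\big(p_{i'}^2+2T_0^{-2}(p_i-p_{i'})^2\big)
\]
and of a block of rank $0$ or $2$ coming from $(\ba_J,\bb_0',\bc_0)$. For generic $T_0$, a block with $\nu_{i'}\ne0$ has rank $2$. So the sum has rank at least $3$, which suffices, unless the support of $\nu$ is $\{i,i'\}$ or consists of two triangles $i,j$ of the chain. In these two cases we restore the ratio $\la_i$ alone. Then $Q_\nu$ equals, respectively,
\[
\nu_i\nu_{i'}(p_i-p_{i'})^2+4\nu_i\la_ix_i^2+4\nu_{i'}T_0^{-2}(p_i-p_{i'}-\la_ix_i)^2,\qquad\nu_i\nu_j(p_i-p_j)^2+4\nu_i\la_ix_i^2 .
\]
Both have rank $2$ for generic $T_0$ and small $\la_i\ne0$.

We must therefore avoid the zeros of $O(K_d^r)$ nonzero polynomials of bounded degree. This can be done at a rational point of $\cQ$ of height at most $K_d^C$, with $T_0\equiv2$ and $\la_1\equiv\dots\equiv\la_J\equiv1$ modulo $5$. The quantities in (b) are then at least $K_d^{-C}$ in modulus. By induction along the triangles, every non-real vector has slope $\equiv2$, five times its real part is a unit modulo $5$, and every ratio is $\equiv\pm1$. Choose $D\le K_d^C$, prime to $5$, which clears the denominators of the forms $\alpha_\bv$ and satisfies $D\bv\in\LL$ for all $\bv$. Then $4_\La$ holds whenever $D$ divides $X$, $N$ and all the $p_j$, and $5\nmid N$.

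\emph{The polynomials behind $6_\La$.} Let $n''=N\bc+\alpha_\bc$ and $\im n=Nh$, where $0\neq h\in(5D)^{-1}\ZZ$. Once $3_\La$ holds, the hypothesis of $6_\La$ forces $|n|^2+|n'|^2-|n''|^2=E_j$, since both sides lie in $\frac15\ZZ$. This equation is equivalent to
\begin{equation}\label{eq:conic}
(\re n-\re n')^2=(N\bc+\alpha_\bc-p_j)^2-4N^2h^2+4\la_jx_j^2 .
\end{equation}
Only $O(D)$ values of $h$ can occur. The discriminant of the right side, as a polynomial in $N$, is a constant times
\begin{equation}\label{eq:disc}
h^2(\alpha_\bc-p_j)^2-(\bc^2-4h^2)\la_jx_j^2 .
\end{equation}
Let $j'$ be the triangle with hypotenuse $\bc$. If $j\ne j'$, then \eqref{eq:disc} is a nonzero polynomial in $(X,p)$, because $p_{j'}$ occurs in $\alpha_\bc$ but not in $x_j$. If $j=j'$, it vanishes identically only when $\pm h$ are the imaginary parts of the legs of that triangle. For these $h$, the solutions $\{n,n'\}$ of \eqref{eq:conic} are the legs in $\La$ and their complex conjugates. The latter are not in $\LL$, by $4_\La$.

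\emph{The sets $S_m$, $m\le d-2$.} Take provisionally $\Theta_j^0=\widetilde\Theta_j$. We obtain $2_\La$ at level $\ell_{m+1}$ with the bound $1$ in Definition \ref{def:sep} replaced by $5K_{m+1}$. It will then survive a change of each $\Theta_j^0$ by at most $2$.

Choose the $M_j^m\in[P_m,2P_m]$ independently and uniformly. For $m=d-2$, restrict them to the residue classes for which $D$ divides $p_j=p_j^{d-1}+1$. There are at most $\ell_m^C$ events to avoid, and we check that each has probability at most $P_m^{-c}$. This is clear for the failure of genericity. In the separation conditions,
\[
p=\sum\nu_jp_j^m-\sum\nu_jM_j^m,\qquad E=E^*-\sum\nu_j(M_j^m)^2,
\]
where $E^*$ ranges over $O(K_{m+1})$ integers that are fixed in advance. The equations $p=0$ and $E=p^2$ are nontrivial polynomial equations, which takes care of (S1). For (S2), fix all the variables except one with $\nu_i>0$. Then $2E-p^2$ has negative leading coefficient, and Jarn\'ik's bound applies.

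For (S0), take $\nu_i\ne0$ and write $p=\tilde p-\nu_iM_i^m$, $E=\tilde E-\nu_i(M_i^m)^2$. If $p\mid E$, then $p\mid\nu_i\tilde E-\tilde p^2$. This is a nonzero polynomial in the other variables. Indeed, it has a mixed term if $\nu$ has at least three nonzero entries, and otherwise it has a linear term, since the $p_j^m$ are distinct. When its value is nonzero, it has $P_m^{o(1)}$ divisors, so it excludes only that many values of $M_i^m$.

For $m=d-2$ we add three requirements, each of which again fails with probability at most $P_m^{-c}$. First, $|\sum\nu_jp_j|\ge P_{d-2}^{1/2}$ for $0<|\nu|\le2K_d$. Second, $Q_\nu+2t$ has nonzero discriminant in $X$ for all $\nu$ as in (c) and all integers $|t|\le K_d$. By (b) and (c), this discriminant is a nonzero polynomial in $p$. Third, the nonzero polynomials \eqref{eq:disc} remain nonzero as polynomials in $X$.

\emph{The set $S_{d-1}$.} Choose $X$ uniformly among the multiples of $D$ in $[P_{d-1},2P_{d-1}]$. With high probability it is not a zero of the nonzero polynomials \eqref{eq:disc}. We check that, with high probability, (S0)--(S2) hold for $p=\sum\nu_jp_j$ and $E=\sum\nu_jE_j+t$, $|t|\le K_d$.

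Condition (S1) follows from (b), because $X$ is so large. For (S2) we use Jarn\'ik's bound. The discriminant vanishes only for $\nu=2\be_j$ and $t=0$. In that case $2E-p^2=8\la_jx_j^2$ is not a square, since $x_j\neq0$ and $8\la_j\equiv\pm2$ modulo $5$. For (S0), note that $E$ is a quadratic polynomial in $X/D$ with integer coefficients, whose leading coefficient is nonzero and at most $K_d^C$. If $p$ divides three of its values, it divides the leading coefficient times the product of the three differences of the arguments. So $p$ divides at most two out of any $P_{d-2}^{1/10}$ consecutive values.

Now choose integers $M_j$ with $|\Theta_j^{d-1}+2M_j+1-E_j|\le1$. Then $M_j=\kappa_jX^2+O(B_{d-1}X)$, so (b) gives the bounds in $1_\La$.

\emph{The set $\La$.} By Jarn\'ik's bound we can choose $N=qD\in[P_d,2P_d]$, with $q_0\mid q$ and $5\nmid q$, so that \eqref{eq:conic} has no solution when \eqref{eq:disc} is nonzero. By \eqref{eq:exact}, a change of at most $2$ in each $\Theta_j^0$ now achieves $3_\La$. Then $|\Theta_j-E_j|\le3\cdot10^{-3}$, and $2_\La$ and $6_\La$ follow. The set $S_d$ is generic by (b).

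In $5_\La$, the coefficient of $N^2$ in $(n-p)\cdot(n'-p)$ must vanish. By (a), either $n''\in\{n,n'\}$, or the two given points occupy their places in some triangle $j$. In the second case the coefficient of $N$ is $p_j-p$ times the real part of the third vector of that triangle. Hence $p=p_j$.
\end{proof}

\section{Construction of the tuned harmonics}\label{sec:harm}
We write $\widehat F(k)$ for the Fourier coefficients of a function on $\TT^S$.

\begin{theorem}\label{thm:harm}
Let $\cT\in\mathfrak T$ and $\eta>0$. For arbitrarily large $\ell=\ell_d$ there are a set $\La$ as in Theorem \ref{thm:Lambda}, and a chart of level $\ell$ whose central torus is within $\eta/4$ of $\cT$ in $H^s$, with the following properties. The chart comes from the tuned case of Proposition \ref{prop:B}, with tuned vectors generated by $k_1,\dots,k_r$. These have charge $1$ and satisfy $|k_j|\le K$, $\pi(k_j)=p_j$ and $k_j\cdot\omega(0)=\Theta_j$. Moreover:
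\begin{itemize}
\item[(i)] Let $F=f(\cdot,0,0)$. There is $g\in[1/B,1]$ such that $|\widehat F(k_j)|=gg_j(1+o(1))$ as $\ell\to\infty$. The sum of $|\widehat F(k)|$ over the other tuned $k$ of charge $1$ with $|k|\le K$ is $o(g)$.
\item[(ii)] Let $k$ be not tuned, with $|k|\le K$ and $p=\pi(k)$. Let $n''\in\La$ and $n,n'\in\LL_q$ satisfy $n+n'-n''=p$ and $|(n-p)\cdot(n'-p)|\le L$. Then $|\Omega_n^0+\Omega_{n'}^0-\Omega_{n''}^0-k\cdot\omega(0)|\ge1/B$.
\end{itemize}
\end{theorem}

\begin{proof}
We may add $r$ generic sites to a chart of high level in the sequence defining $\cT$, and pass to the limit again. By \eqref{eq:move} this can be done while moving the torus by less than $\eta/8$. So assume that $S$ contains distinct nonzero sites $i_1,\dots,i_r$. Take a chart of large level $\ell_0$ in the defining sequence.

\emph{Harmonics of a high power.} Put $b=\lceil B_0^{s+11}\rceil$ and $d=b^2$. Let $\theta_*$ maximize $|f(\cdot,0,0)|$. The components of $\nabla_\theta\arg f$ add up to $1$, so there is $k_*\in\ZZ^S$ of charge $d$ with $k_*=d\,\nabla_\theta\arg f(\theta_*,0,0)+O(1)$. Define
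\[
k_j^0=k_*+b(\be_{i_j}-\be_0).
\]
The map $\varpi\mapsto(k_j^0\cdot\varpi)_j$ has a right inverse of norm $O(1/b)$. Indeed, given $t\in\RR^r$, take $\varpi=b^{-1}\sum t_j\be_{i_j}$ and subtract $(k_*\cdot\varpi/d)(1,\dots,1)$.

Apply Theorem \ref{thm:Lambda} with $p_j^0=\pi(k_j^0)$ and $\widetilde\Theta_j=k_j^0\cdot\omega(0)$. By (C2) there is $y_*=O(1/b)$ with $k_j^0\cdot\omega(y_*)=\Theta_j^0$ for all $j$.

Let $F=f(\cdot,y_*,0)$. By the uniform bounds at the end of Section \ref{sec:NF}, $|F|$ has a uniformly nondegenerate maximum at a point $\theta_F=\theta_*+O(1/b)$. Thus $k_j^0-d\,\nabla\arg F(\theta_F)=O(b)$. The function $F^de^{-ik_j^0\cdot\theta}$ is invariant under the common phase. In its integral over the quotient, put $\theta=\theta_F+x/b$ and divide by the value at $\theta_F$. The integrand is dominated by a fixed Gaussian. Along subsequences it converges to a complex Gaussian, whose integral is not zero. Therefore
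\begin{equation}\label{eq:power}
|\widehat{F^d}(k_j^0)|\ge c\,b^{1-|S|}\max|F|^d .
\end{equation}

\emph{The successive charts.} For $m=0,\dots,d-1$, apply the tuned case of Proposition \ref{prop:B} at level $\ell_m$, with $S'=S_m$, $l_j=l_j^m$ and $\eps=P_m^{-3s-3}$. Put $k_j^{m+1}=k_j^m+l_j^m$. For $m\ge1$ we take $y_*=0$, and the right inverse is provided by the sites of $S_{m-1}$. For $m\le d-2$ we take $\xi_M=\eps^2$. The remaining actions are chosen below. Separation is $2_\La$. By \eqref{eq:move}, the central torus moves in all by at most $4/B_0$.

We have to check that $S_{d-1}$ is admissible. For $l\in\ZZ^{S_{d-1}}$ put $\nu_j=l_{M_j}+l_{M_j+1}$. Condition (A1) follows from $1_\La$, applied to $\pi(l)$ if $\nu\ne0$ and to $\sE(l)$ if $\nu=0$. So does (A2) if $|\nu|=3$. Otherwise, up to sign, $l=\be_M\pm l_i^{d-1}$ with $M\in\{M_j,M_j+1\}$. The divisor is then large for $z_n^+$. For $z_n^-$ it equals
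\[
2\,\big|\pm M_i-(\pi(k)\pm1)M_j\big|+\OO(1),
\]
which is large unless $i=j$ and $\pi(k)=0$. In this last case $k$ has charge $0$, and the divisor is $|k\cdot\omega-x|$, where $x$ is one of $2r$ known numbers close to $2$. This is harmless for $k=0$. If $k\ne0$, then $k$ is not tuned, by (S0). It thus suffices to put these numbers $x$ in the sets $\EE_k$ of the step $m=d-2$.

In the step $m=d-1$ we let $\EE_k$ consist of the numbers $\Omega_n^0+\Omega_{n'}^0-\Omega_{n''}^0$ in (ii). There are $O(D)$ possible values of $\im n$, and each gives $O(1)$ numbers in a unit interval. As $D\ll B_{d-1}$, this choice is allowed, and it proves (ii).

\emph{The invariance equation.} Consider one of these steps. Write \eqref{eq:Fprime} as $F'=F^1+\varphi$, and let $\varphi_l(\theta)$ be the coefficient of $e^{il\cdot\phi}$ in $\varphi$. The mass is constant on the central torus, and this torus is invariant up to negligible errors. So, up to such errors, for $\kappa=(k,l)$ with $|k|\le K$ and $|l|\le K'$,
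\[
\big(\kappa\cdot\omega'(0)-\Omega^0_{\pi(\kappa)}+2\mathcal M\big)\widehat{F'}(\kappa)=\widehat{|F'|^2F'}(\kappa).
\]
The factor on the left is $D_l+\OO(1+|\pi(l)|)$, where $D_l=\sE(l)-\pi(l)^2$. The harmonics with $|k|>K$ are negligible. Hence, if $|D_l|\ge L(1+|\pi(l)|)$, then
\begin{equation}\label{eq:inv}
D_l\varphi_l=\mathcal N_l+\OO\big(\|\mathcal N_l\|/L+\eps^3\big),\qquad\mathcal N=2|F^1|^2\varphi+(F^1)^2\ol\varphi+2F^1|\varphi|^2+\ol{F^1}\varphi^2 .
\end{equation}

\emph{Lowering the power.} We claim that, at each level $\ell_m$ with $m\le d-1$, the function $F=f(\cdot,y_*,0)$ satisfies
\begin{equation}\label{eq:claim}
|\widehat{F^{d-m}}(k_j^m)|\gtrsim\max|F|^{d-m}.
\end{equation}
For $m=0$ this is \eqref{eq:power}. Assume it for some $m\le d-2$, and put $c=d-m$, $M=M_j^m$, $l=-\be_M$. Then $D_l=-2M^2$, and \eqref{eq:Fprime} and \eqref{eq:inv} give
\[
\varphi_l=-\frac{\sqrt{I_M}}{2M^2}\big(F^2+\OO(1/L)\big).
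\]
We have $c\lesssim1$, $|F|\ge\epsilon_0/2$, $F^1=F+\OO(1/L)$ and $\eps M^2\le1/L$. Expanding $(F^1+\varphi)^{c-1}$ to first order in $\varphi$, we get
\[
\widehat{(F')^{c-1}}(k_j^{m+1})=-\frac{(c-1)\sqrt{I_M}}{2M^2}\Big(\widehat{F^c}(k_j^m)+\OO(L^{-1})\max|F|^c\Big).
\]
Its modulus is at least $\max|F'|^{c-1}/B'$. This proves \eqref{eq:claim} at the next level, with no accumulation of constants.

\emph{The last step.} At level $\ell_{d-1}$ we now know that $|\widehat F(k_j^{d-1})|\ge1/B$. Put $g=\eps^2P^{-2}B^{-2}$, and choose
\[
\xi_{M_j}=\xi_{M_j+1}=gg_j|M_j|\big/|\widehat F(k_j^{d-1})| .
\]
These values are in the range allowed by Proposition \ref{prop:B}. Let $l=\sum\nu_jl_j^{d-1}$ with $0<|l|\le K'$. By $1_\La$ we have $|D_{\pm l}|\ge P^2/B$. So \eqref{eq:inv}, for $l$ and $-l$ together, gives $\varphi_{\pm l}=\OO(\eps^2/P^2)$. Consequently, by \eqref{eq:Fprime},
\[
\mathcal N_l=2\sqrt{I_{M_j}I_{M_j+1}}\,F+\OO(\eps^2/L)\quad\text{if }l=l_j^{d-1},\qquad\mathcal N_l=\OO(\eps^2/L)\quad\text{if }|\nu|\ge2 .
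\]
In the first case $D_l=2M_j$, so $|\widehat{F'}(k_j^d)|=gg_j(1+O(1/B))$. In the second case $\varphi_l=\OO(g/L)$, and there are $\OO(1)$ such vectors $l$. This proves (i) with $k_j=k_j^d$. Finally, $|k_j|=O(d)\le K_d$.
\end{proof}

\section{Proof of Approximation Theorem \ref{thm:approx}}\label{sec:approx}
Apply Theorem \ref{thm:toy} with $\delta=\eta/(20\KK)$, and then Theorem \ref{thm:harm}. All scales now refer to $\ell=\ell_d$, and $o(1)$ refers to $\ell\to\infty$. Put
\[
\eps=2\KK\,(N|\bc_0|)^{-s},\qquad n_*=N\bc_0+\alpha_{\bc_0},\qquad\tau=2g\eps t .
\]
The variables $z_n$ are now indexed by $\LL_q\setminus S$, and Lemma \ref{lem:aver} holds for them without change. We split $z=z_\La+z_\perp$ according to whether the index lies in $\La$. A mode is called \emph{thin} if $|\re n|\le L$.

\subsection{The normal form off the axis}
Let $\Phi^1$ be given by Proposition \ref{prop:A} with $S'=S_d$ and $y_*=0$. Compose it with the map in \eqref{eq:decouple} for the pair $(L',\infty)$ in place of $(L,L')$. This extends the normal form to the whole axis, and adds only diagonal terms, terms of degree at least $4$, and negligible terms. We keep the name $\Phi^1$.

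\begin{lemma}\label{lem:NF2}
There are a real point $y_0=\OO(1/L)$ and coordinates that agree with $\Phi^1$ on the axis, on a domain of radius $B^{-C}$ around $y_0$, with the following properties. After translating $y_0$ to $0$, and up to negligible terms,
\[
H=\omega\cdot y+\sum\Omega_n|z_n|^2+H_\La+W+H_{\rm ex}+H_{\rm sp}+\OO\big(|y|^2+|y||z|^2+|z_\perp|^3+|z|^4\big).
\]
The last symbol denotes a series of norm $\OO(1)$ whose monomials vanish to one of the indicated orders. The frequencies are constant, and the four named terms do not depend on $y$.
\begin{itemize}
\item[(a)] $H_\La=\sum_j\gamma_je^{-ik_j\cdot\theta}z_nz_{n'}\ol{z_{n''}}+\mathrm{c.c.}$, where $(n,n',n'')$ is the $j$-th triangle. Its divisors vanish, and $|\gamma_j|=2gg_j(1+o(1))$.
\item[(b)] $W=\OO(1)$ is a Hermitian form in the thin modes off the axis, which couples only modes with equal imaginary parts.
\item[(c)] $H_{\rm ex}=\OO(1)$ is real linear in $z_\La$, and is a Hermitian form in $z_\perp$.
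\item[(d)] $H_{\rm sp}$ consists of monomials $e^{-ik\cdot\theta}z_nz_{n'}\ol{z_{n''}}$ with $n''\in\La$ and $n,n'\notin\La$, and their conjugates. For each $n''$, the sum over $k$ of the supremum of their coefficients is $O(g)$. It is $o(g)$ if $n''$ is on the axis.
\item[(e)] The original variables are $a=U(\theta)+z_\La+\OO(|y|+|z_\perp|+|z|/L+|z|^2)$, where $U(\theta)$ is within $\eta/4+o(1)$ of $\cT$ in $H^s$.
\end{itemize}
\end{lemma}

\begin{proof}
Substitute $\Phi^1$ on the axis, and put $a_n=z_n$ elsewhere. By Proposition \ref{prop:A}, the terms that involve only the axis already have the stated form. Every other monomial contains at least two variables off the axis. We use only such monomials in the generating functions, so the axis stays pointwise fixed. Below, $|k|\le K$ and $p=\pi(k)$.

First apply Lemma \ref{lem:aver}, with $\gamma=L/2$, to the following monomials and their conjugates:
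\begin{itemize}
\item $z_nz_{n'}$ and $z_nz_{n'}z_{n''}$;
\item $z_n\ol{z_{n'}}$, with $n\ne n'$ not both thin;
\item $e^{-ik\cdot\theta}z_nz_{n'}\ol{z_{n''}}$ with $|(n-p)\cdot(n'-p)|>L$.
\end{itemize}
Their divisors are at least $L/2$. This follows from $|\im n|\ge q/5$ off the axis, from conservation of momentum, and from \eqref{eq:triad}. The rest of the Hamiltonian changes by $\OO(1/L)$. Besides $\sum\Omega_n^0|z_n|^2$, the quadratic part off the axis now consists of $W$ and of terms $e^{ik\cdot\theta}y^\alpha|z_n|^2$ with $n$ not thin. The latter are $\OO(1/L)$, because of the restriction $n_1\ne n_2,n_4$ in \eqref{eq:H}.

Absorb the terms with $k=0$ in the frequencies. Every mode that is not thin then has frequency $\Omega_n(y)=\Omega_n^0+\OO(1/L)$. By $3_\La$ and Brouwer's theorem, there is $y_0=\OO(1/L)$ at which the $r$ divisors in (a) vanish. Freeze all the coefficients at $y_0$, and put the differences in the remainder. By (C3), the terms $e^{ik\cdot\theta}|z_n|^2$ with $k\ne0$ and $n$ not thin are removed by rotations $z_n\mapsto e^{i\chi_n(\theta)}z_n$ with $\chi_n=\OO(1/L)$. These change $y$ by $\OO(|z|^2)$, and they create no new products of three variables $z$. At this point, if none of $n,n',n''$ is thin and one is off the axis, a surviving monomial $e^{-ik\cdot\theta}z_nz_{n'}\ol{z_{n''}}$ has coefficient
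\begin{equation}\label{eq:coef}
2\,\ol{\widehat F(k)}+\OO(1/L).
\end{equation}
The factor $2$ is absent if $n=n'$, and the bound on the error holds after summing over $k$.

We now classify the surviving cubic monomials that contain a variable of $\La$. If exactly one entry is in $\La$, and it is $n$ or $n'$, the monomial goes to $H_{\rm ex}$. By $5_\La$, in all the other cases $n''\in\La$.

Suppose that $n''\in\La$ and that $n$ is thin. Then $|\re(n'-p)|\asymp N$, so $|\im n\,\im n'|\le CLN<q^2/25$. Hence $\im n\,\im n'=0$, and then $\re n=p$. If $\im n\ne0$, then $n'\in\ZZ$, and $n''$ is off the axis with integer real part, against $4_\La$. So the monomial is $e^{-ik\cdot\theta}z_p|z_{n''}|^2$, and its divisor is at least $1/(2B)$ by (C3).

Suppose that $n''\in\La$ and that neither $n$ nor $n'$ is thin. If $k$ is not tuned, the divisor is at least $1/(2B)$ by Theorem \ref{thm:harm}(ii).

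Remove by one Birkhoff step all the monomials with $n''\in\La$ whose divisor is at least $1/(2B)$. The generating function is independent of $y$ and of the variables in $W$, so it commutes with $W$. Hence the step contributes only to the remainder. The monomials left have no thin mode, and $k$ is tuned. If $n$ or $n'$ is in $\La$, they come from a triangle $j$ by $5_\La$, and $k=k_j$ by (S0). These form $H_\La$, and the others form $H_{\rm sp}$. The bounds in (a) and (d) follow from \eqref{eq:coef}, Theorem \ref{thm:harm}(i) and $6_\La$. Part (e) follows from the formula for $f^1$ in Proposition \ref{prop:A}, with $U=\Phi^1(\cdot,y_0,0)$.
\end{proof}

\subsection{The torus $\cT'$ and the norms}
Apply the free case of Proposition \ref{prop:B} at this point $y_0$, with $\xi_M=\eps^2$ for all $M\in S_d$. Let $\cT'\in\mathfrak T$ be the limit torus of the resulting chart. It is within $2/B'$ of the central torus. By \eqref{eq:Fprime}, we have $|n_*|^s|a_{n_*}|=2\KK(1+o(1))$ on $\cT'$. This gives part (i) of Theorem \ref{thm:approx} for small $\eta'$. We choose $\eta'>0$ last, as small as needed.

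Write $|n|_\infty=\max(|\re n|,|\im n|)$, and for $R\ge1$ define
\[
m_{R,t}(n)=\max(1,|n|_\infty/R)^{s_1}+e^{-\eta't}\max(1,|n|_\infty/R)^s .
\]
We use the norms
\[
\|z\|_t=\|z\|_{\ell^1}+\|m_{N,t}z\|_{\ell^2},\qquad|z|_t=\|m_{NL,t}z\|_{\ell^2}.
\]
The weights satisfy $m(n_1+\dots+n_j)\le j^s\sum m(n_i)$, and all sites are $O(N)$. By Young's inequality, our bounds on series therefore give the corresponding bounds in $\|\cdot\|_t$ for maps, vector fields and their derivatives, uniformly in $t$ and $\eta'$. The horizontal lines of $\LL_q$ are $N/(5D)$ apart, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:norms}
|z|_t\le\|z\|_t\le N^{1/2}L^{s+2}|z|_t\le\eps^{-1/2}L^{-2}|z|_t .
\end{equation}
The last inequality uses $s>1$.

Let $w\in\cW(\cT',\eta')$ be supported in $\LL_q$. It is within $C\eta'$ of $\cT'$ in the norm $\|\cdot\|_t$. Our change of variables is a finite composition of flows and polar coordinates, so its inverse is Lipschitz near $\cT'$ in these norms, uniformly in $t$ and $\eta'$. By Proposition \ref{prop:B}(c), for small $\eta'$ the coordinates $(\theta^w,y^w,z^w)$ of $w$ satisfy, for all $t\geq0$,
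\[
|y^w|+\|z_\perp^w\|_t\lesssim\eps^2,\qquad|z_M^w|=\eps(1+o(1))\quad(M\in S_d),
\]
and the part of $z^w$ off the axis has norm at most $\eps^5$.

We index $\La$ by the skeleton and choose phases $\vartheta_\bv(t)$. Put $\vartheta_{\bc_i}=\arg z_{\bc_i}^w$, and $\vartheta_\bv=\Omega_\bv t$ for $\bv=\ba_0,\bb_1,\dots,\bb_J$. The remaining phases are determined, one for each triangle, by
\[
i\gamma_j\exp i\big(\vartheta_\bv+\vartheta_{\bv'}-\vartheta_{\bv''}-k_j\cdot\theta^w\big)>0 .
\]
Lemma \ref{lem:NF2} gives $\dot\theta^w=\omega+\OO(\eps^2)$ and $\dot\vartheta_{\bc_i}=\Omega_{\bc_i}+\OO(\eps^2)$. Since the divisors of $H_\La$ vanish, $\dot\vartheta_\bv=\Omega_\bv+\OO(\eps^2)$ for every $\bv$.

\subsection{The fixed point argument}
We look for $u$ with coordinates
\[
\theta^w+\tilde\theta,\qquad y^w+\tilde y,\qquad z_\perp^w+\zeta,\qquad z_\bv^w+\eps e^{i\vartheta_\bv}\big(\beta_\bv(\tau)-\beta_\bv^\infty+\psi_\bv\big),
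\]
where $\beta$ is the orbit of Theorem \ref{thm:toy}. Let $\varrho>0$ be a small constant, independent of $\ell$. Let $\mathcal Z$ be the convex set of paths, continuous in each coordinate, such that
\begin{equation}\label{eq:ball}
|\tilde\theta|\le L^2\eps e^{-\tau/2},\qquad|\tilde y|\le L\eps^2e^{-\tau/2},\qquad|\zeta|_t\le L^2\eps^2e^{-\tau/2},\qquad|\psi|\le\varrho e^{-\tau/2}.
\end{equation}
By \eqref{eq:norms}, these paths satisfy $\|\zeta\|_t\le\eps^{3/2}e^{-\tau/2}$. Along both $u$ and $w$, the sizes of $y$, $z_\La$ and $z_\perp$ are therefore $O(L\eps^2)$, $O(\eps)$ and $O(\eps^{3/2})$. Their differences obey the same bounds with an extra factor $e^{-\tau/2}$. Subtracting the equations of $w$ from those of $u$, and using Lemma \ref{lem:NF2} and $g\ge1/B$, we obtain
\begin{align}
\dot{\tilde\theta}&=\OO(L\eps^2)e^{-\tau/2},\qquad\dot{\tilde y}=\OO(\eps^3)e^{-\tau/2},\label{eq:e1}\\
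\frac{d\psi}{d\tau}&=D\mathcal X(\beta(\tau))\psi+\big(O(\varrho^2)+o(1)\big)e^{-\tau/2},\label{eq:e2}\\
\dot\zeta&=i\mathcal S(t)\zeta+\mathcal B(t)\ol\zeta+\OO(L\eps^3)e^{-\tau/2}.\label{eq:e3}
\end{align}
The error in \eqref{eq:e3} is measured in $\|\cdot\|_t$. The self-adjoint operator $\mathcal S$ comes from $\sum\Omega_n|z_n|^2+W+H_{\rm ex}$, and $\mathcal B$ comes from $H_{\rm sp}$. Both are evaluated along $u$. The terms in which the difference of the operators along $u$ and $w$ acts on $z_\perp^w$ are included in the error.

Given a path in $\mathcal Z$, evaluate $\mathcal S$, $\mathcal B$ and all the errors on it, and solve the resulting linear equations as follows.

Integrate \eqref{eq:e1} from $t=+\infty$. This costs a factor $(g\eps)^{-1}\lesssim\eps^{-1}$, and gives the first two bounds in \eqref{eq:ball}.

The real linear operator $D\mathcal X(\beta^\infty)$ is symmetric. Its eigenvalues are $0$ and the numbers $\pm g_j$ of the closing triangles, so none equals $-1/2$. Thus $\frac d{d\tau}-D\mathcal X(\beta^\infty)$ has a bounded right inverse on functions that are $O(e^{-\tau/2})$. By a Neumann series, the same holds for $\frac d{d\tau}-D\mathcal X(\beta(\tau))$ on some half-line $[\tau_0,\infty)$. Solving backwards extends this right inverse to $[0,\infty)$. Applied to \eqref{eq:e2}, it gives the last bound in \eqref{eq:ball}, for small $\varrho$ and large $\ell$.

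For \eqref{eq:e3} we use an energy estimate in $|\cdot|_t$. The weight $m_{NL,t}$ commutes with the diagonal part of $\mathcal S$ and with $W$. The form $H_{\rm ex}$ couples modes at distance $O(N)$, whose weights have ratio $1+O(1/L)$. Its contribution to the growth rate is therefore $\OO(\eps/L)=o(g\eps)$. The components of $z_\La$ off the axis are $O(\eps e^{-\tau/2}+\eps^5)$. So by Lemma \ref{lem:NF2}(d), the norm of $\mathcal B$ is at most $g\eps(Ce^{-\tau/2}+o(1))$. The time dependence of the weight contributes $\eta'=o(g\eps)$. Hence the backward propagator from $\tau'$ to $\tau\le\tau'$ has norm at most $Ce^{(\tau'-\tau)/4}$. Integrating from $+\infty$ gives $|\zeta|_t\lesssim L\eps^2e^{-\tau/2}$, which implies the third bound in \eqref{eq:ball}. This is the only solution with that decay.

We have defined a map from $\mathcal Z$ to itself. Give $\mathcal Z$ the topology of locally uniform convergence of each coordinate. On bounded time intervals, $\zeta$ is bounded in $H^s$, so this convergence implies convergence in $\ell^1$. The image of the map is relatively compact by the Arzel\`a--Ascoli theorem. The map is continuous, because one can pass to the limit in the linear equations and their solutions are uniquely specified. The Schauder--Tychonoff theorem gives a fixed point. It is a solution $u$ of \eqref{eq:H}, supported in $\LL_q$ and locally bounded in $H^s$, hence continuous in $H^s$.

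\subsection{The Sobolev norms}
We have $\|z\|_{H^{s_1}}\le CN^{s_1}\|z\|_t$ and $\|z\|_{H^s}\le CN^se^{\eta't}\|z\|_t$. By \eqref{eq:ball},
\[
\|u(t)-w(t)\|_{H^{s_1}}\lesssim N^{s_1}L^2\eps e^{-g\eps t}.
\]
Since $s_1<s$, this is at most $e^{-\eta't}$. Next, put $U=U(\theta^w+\tilde\theta)$. Lemma \ref{lem:NF2}(e) gives $u=U+z_\La+o(\eps)$ in the norm $\|\cdot\|_t$. Hence $\|u-U\|_{H^{s_1}}=o(1)$, and
\[
\|u-U\|_{H^s}\le\frac{2\KK}{|\bc_0|^s}\Big(\sum_\bv|\bv|^{2s}|\beta_\bv(\tau)|^2\Big)^{1/2}+C\varrho+o(1)e^{\eta't}.
\]
Take $\varrho$ so small that $C\varrho\le\eta/10$. By Theorem \ref{thm:toy}, the first term on the right is at most $\eta/10$ at $\tau=0$. It is therefore at most $\eta/5$ on some interval $[0,\tau_1]$ independent of $\ell$. For $\tau\ge\tau_1$ it is bounded independently of $\ell$, while $t\ge\tau_1/(2g\eps)\to\infty$. So it is at most $\eta e^{\eta t}/5$ for all $t\geq0$. Since $U$ is within $\eta/4+o(1)$ of $\cT$, we conclude that $u\in\cW(\cT,\eta)$ for large $\ell$. This proves Theorem \ref{thm:approx}.

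\end{document}
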